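\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true, urlcolor=blue, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{question*}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\title[A monotonicity formula for $p$-harmonic maps]{A monotonicity formula for $p$-harmonic maps and the $C^{p'}$-regularity conjecture for $2<p\leq 9/4$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove the $C^{p'}$-regularity conjecture for $2<p\leq 9/4$ in every dimension, both for the $p$-Poisson equation and for the $p$-Poisson system. The proof rests on a monotonicity formula for Gaussian averages of $p$-harmonic maps, whose constants depend neither on the dimension nor on the number of components. In the same range of $p$, we deduce that the flux of a $p$-harmonic map is continuously differentiable, and we obtain the optimal spatial regularity for the parabolic $p$-Laplace equation.
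\end{abstract}

\maketitle

\section{Introduction}
Solutions to equations driven by the $p$-Laplacian are smooth where their gradient does not vanish, provided that the data are smooth. At critical points the operator degenerates, and in three or more dimensions it is not known how much regularity survives. The basic model is
\begin{equation}\label{eq-poisson}
    -\Delta_p u\coloneqq-\operatorname{div}(|Du|^{p-2}Du)=F,\qquad u:B_1\subset\mathbb R^n\to\mathbb R^N,
\end{equation}
with $p>2$ and $F$ bounded. This is the $p$-Poisson equation if $N=1$ and the $p$-Poisson system if $N\geq2$. Solutions with $F=0$ are called $p$-harmonic.

The elliptic problem also governs the evolution equation
\begin{equation}\label{eq-parabolic}
    u_t=\Delta_pu .
\end{equation}
Indeed, Lee--Lian--Yun--Zhang \cite{LLYZ25} proved that $u_t$ is locally bounded for scalar solutions to \eqref{eq-parabolic}, so that almost every time slice solves \eqref{eq-poisson}. Their gradient estimate is stated in terms of the unknown optimal exponent for \eqref{eq-poisson}. In this paper we determine that exponent on an explicit interval of values of $p$, in all dimensions.

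\subsection{Optimal regularity}
Let $p'=p/(p-1)$. The function $|x|^{p'}$ has constant $p$-Laplacian, and its gradient has H\"older exponent exactly $1/(p-1)$. It is expected that no solution is less regular.

\begin{conjecture*}[$C^{p'}$-regularity conjecture]
If $p>2$, $N=1$ and $F\in L^\infty(B_1)$, then every weak solution to \eqref{eq-poisson} belongs to $C^{1,\frac1{p-1}}_{\mathrm{loc}}(B_1)$.
\end{conjecture*}

The conjecture holds in the plane \cite{ATU17}. For $n\geq3$, it was recently established for $2<p<2+\varepsilon_n$ by Lee--Lee \cite{LL26} and for $p\geq p_0(n)$ by Ma--Wang--Zhu \cite{MWZ26a}. Both thresholds depend on the dimension. They come from indirect arguments and are not explicit, so these theorems do not decide the conjecture for any prescribed value of $p$. Moreover, all three results concern scalar equations. This leaves the following question open.

\begin{question*}
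Is there an explicit interval of exponents $p>2$ on which the conjecture holds in every dimension? Does the same regularity hold for systems?
\end{question*}

Our first main theorem answers both parts.

\begin{theorem}\label{thm-main}
Let $n\geq2$, $N\geq1$ and $2<p\leq 9/4$. Let $u\in W^{1,p}(B_1;\mathbb R^N)$ be a weak solution to \eqref{eq-poisson} with $F\in L^\infty(B_1;\mathbb R^N)$. Then $u\in C^{1,\frac1{p-1}}_{\mathrm{loc}}(B_1)$ and
\begin{equation*}
    \|Du\|_{C^{0,\frac1{p-1}}(B_{1/2})}\leq C\left(\|u\|_{L^p(B_1)}+\|F\|_{L^\infty(B_1)}^{\frac1{p-1}}\right),
\end{equation*}
where $C>0$ depends only on $n$, $N$ and $p$.
\end{theorem}

The exponent is optimal for all $n$ and $N$, by the example above. For $N\geq2$, we do not know of an earlier result of this kind for any $p>2$. We emphasize that Theorem~\ref{thm-main} does not settle the whole conjecture: nothing is proved here for $p>9/4$.

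Theorem~\ref{thm-main} follows from a monotonicity formula. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$. For $u:\mathbb R^n\to\mathbb R^N$ and $r>0$, set
\begin{equation*}
    u^r(x)\coloneqq\frac{u(rx)}r,\qquad m(r)\coloneqq\int Du^r\,d\gamma,\qquad M(r)\coloneqq\int D^2u^r\,d\gamma,
\end{equation*}
and
\begin{equation}\label{eq-W}
    W(r)\coloneqq|M(r)|^2+3\int|Du^r(x)-m(r)-M(r)x|^2\,d\gamma(x)-|m(r)|^2 .
\end{equation}
We also set
\begin{equation}\label{eq-alpha}
    \alpha_p\coloneqq1-0.7995\,(p-2).
\end{equation}
Since $(p-1)\alpha_p-1=(p-2)\big(1-0.7995\,(p-1)\big)$, we have
\begin{equation}\label{eq-gap}
    \alpha_p>\frac1{p-1}\qquad\text{for }2<p\leq\frac94 .
\end{equation}

\begin{theorem}\label{thm-monotone}
Let $n\geq2$, $N\geq1$ and $2<p\leq9/4$. Let $u:\mathbb R^n\to\mathbb R^N$ be $p$-harmonic, and suppose that $Du$ has at most polynomial growth. Then:
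\begin{enumerate}[label=(\roman*)]
    \item the function $r\mapsto r^{-2\alpha_p}W(r)$ is nondecreasing on $(0,\infty)$;
    \item if $|Du(x)|\leq C(1+|x|)^\beta$ in $\mathbb R^n$ for some $\beta\in[0,\alpha_p)$, then $u$ is affine.
\end{enumerate}
\end{theorem}

\subsection{Strategy of the proof}
Write $\varepsilon=p-2$. A $p$-harmonic map satisfies $\Delta u=-\varepsilon f$ with $|f|\leq|D^2u|$. When $N=1$, $f$ is the second derivative of $u$ in the direction of $Du$. We expand $u^r$ in Hermite polynomials and follow the coefficients as $r$ varies. For $\varepsilon=0$, the slowest nonconstant part of $Du$ comes from the quadratic mode and grows at rate $1$. We have to show that $f$ lowers this rate by less than $\varepsilon/(1+\varepsilon)$.

Consider first a homogeneous quadratic polynomial $v$ with $|D^2v|=1$. The loss of rate is then $\varepsilon\chi$, where
\begin{equation*}
    \chi=\int f\cdot\mathcal Nv\,d\gamma,\qquad \mathcal N\coloneqq-\Delta+x\cdot D .
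\end{equation*}
The Cauchy--Schwarz inequality gives $\chi\leq\sqrt2\,\|f\|_{L^2(\gamma)}\leq\sqrt2$, which is not enough for any $\varepsilon>0$. The main point of the paper is a second bound. The coefficients in $f$ are homogeneous of degree zero in $Dv$. Integrating by parts differentiates them, and the resulting factor $|Dv|^{-1}$ is cancelled by the factor $Dv$ coming from $\mathcal Nv$. What remains is a nonnegative quadratic form in $D^2v$, bounded by $|D^2v|^2-|f|^2$. Hence
\begin{equation}\label{eq-model}
    \chi\leq\min\left\{\sqrt2\,\|f\|_{L^2(\gamma)},\ 1-\|f\|_{L^2(\gamma)}^2\right\}\leq\sqrt3-1<1 .
\end{equation}
The proof of Theorem~\ref{thm-monotone} extends this computation to arbitrary $v$. The weight $3$ in \eqref{eq-W} absorbs the modes of degree at least three, and the negative weight on $|m|^2$ absorbs the linear mode. None of the inequalities involves $n$ or $N$.

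\subsection{Historical background}
H\"older continuity of the gradient goes back to Ural'tseva \cite{Ura68} for equations and to Uhlenbeck \cite{Uhl77} for systems; see also Tolksdorf \cite{Tol83}. The sharp exponent for scalar $p$-harmonic functions in the plane was found by Iwaniec--Manfredi \cite{IM89}. Ara\'ujo--Teixeira--Urbano proved the planar conjecture in \cite{ATU17}, using estimates of Baernstein--Kovalev \cite{BK05}. In \cite{ATU18} they showed that the conjecture follows in any dimension from a uniform $C^{1,\alpha}$ estimate for $p$-harmonic functions with $\alpha>1/(p-1)$. The converse is due to Ma--Wang--Zhu \cite{MWZ26b}. Oh \cite{Oh26} treated axially symmetric solutions for all $p>2$.

For $p$ close to $2$, Pimentel--Rampasso--Santos \cite{PRS20} obtained every fixed exponent less than one. The work closest to ours is that of Lee--Lee \cite{LL26}. For $N=1$ and fixed $n$, they reach the endpoint by compactness and a rigidity analysis of harmonic limits, and they find the first-order behavior of the optimal exponent as $p\to2^+$; see also \cite{Sharp26}. Our proof of Theorem~\ref{thm-monotone} involves no limit in $p$ and no compactness.

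Several of our tools are classical. Viewing the $p$-Laplacian as a Cordes-type perturbation of the Laplacian is due to Manfredi--Weitsman \cite{MW88}. Monotone Gaussian averages are familiar from the work of Poon \cite{Poo96} on linear parabolic equations. The blow-up argument in Section~\ref{sec-applications} is a version for systems of the transfer principle of \cite{ATU17,ATU18}.

\subsection{Applications}
For $F=0$, Theorem~\ref{thm-monotone} gives an explicit H\"older exponent that is independent of $n$ and $N$. By \eqref{eq-gap}, it is large enough to make the flux differentiable.

\begin{theorem}\label{thm-homogeneous}
Let $n\geq2$, $N\geq1$ and $2<p\leq9/4$, and let $u\in W^{1,p}(B_1;\mathbb R^N)$ be $p$-harmonic. For every $\beta\in(0,\alpha_p)$, we have
\begin{equation*}
    \|Du\|_{C^{0,\beta}(B_{1/2})}\leq C\|u\|_{L^p(B_1)},
\end{equation*}
where $C>0$ depends only on $n$, $N$, $p$ and $\beta$. Moreover, $|Du|^{p-2}Du\in C^1(B_1)$.
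\end{theorem}

Combining Theorem~\ref{thm-main} with the time derivative estimate of \cite{LLYZ25}, we obtain the optimal spatial regularity for \eqref{eq-parabolic}.

\begin{theorem}\label{thm-parabolic}
Let $n\geq2$, $N=1$ and $2<p\leq9/4$. Let $u\in C(Q_1)$ be a bounded weak solution to \eqref{eq-parabolic} in $Q_1$. Then
\begin{equation*}
    |Du(x,t)-Du(y,s)|\leq C\left(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\right)\quad\text{for all }(x,t),(y,s)\in Q_{1/2},
\end{equation*}
where $C>0$ depends only on $n$, $p$ and $\|u\|_{L^\infty(Q_1)}$.
\end{theorem}

The solution $|x|^{p'}+n(p')^{p-1}t$ shows that the spatial exponent cannot be improved.

\subsection{Overview}
Section~\ref{sec-preliminaries} contains the notation, the known estimates that we use, and some facts on Hermite expansions. We prove Theorem~\ref{thm-monotone} in Section~\ref{sec-monotone}. Theorems~\ref{thm-main}, \ref{thm-homogeneous} and \ref{thm-parabolic} are deduced from it in Section~\ref{sec-applications}.

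\section{Preliminaries}\label{sec-preliminaries}

\begin{notation}
The following conventions are in force throughout.
\begin{enumerate}[label=(\arabic*)]
    \item We assume $2<p\leq9/4$ and write $\varepsilon=p-2\in(0,1/4]$.
    \item $B_r$ is the ball of radius $r$ centered at the origin, and $Q_r=B_r\times(-r^2,0]$.
    \item Repeated tensor indices are summed, with $i,j,k\in\{1,\dots,n\}$ and $a,b\in\{1,\dots,N\}$. The Euclidean norm of a tensor is denoted by $|\cdot|$.
    \item $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ without subscript are the inner product and the norm of $L^2(\gamma)$, for functions with values in any space of tensors.
\end{enumerate}
\end{notation}

\begin{definition}[Weak solutions]
A map $u\in W^{1,p}_{\mathrm{loc}}(\Omega;\mathbb R^N)$ is a \emph{weak solution} to $-\Delta_pu=F$ in $\Omega$ if
\begin{equation*}
    \int_\Omega|Du|^{p-2}Du\cdot D\varphi\,dx=\int_\Omega F\cdot\varphi\,dx\quad\text{for all }\varphi\in C_c^\infty(\Omega;\mathbb R^N).
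\end{equation*}
\end{definition}

Weak solutions to \eqref{eq-parabolic} are defined in the usual way. Continuous weak solutions coincide with viscosity solutions by \cite{JLM01}.

\subsection{Regularity results for \texorpdfstring{$p$}{p}-Laplace equations and systems}
We quote three known results.

\begin{lemma}[H\"older gradient estimates, \cite{Uhl77,Tol83,DKS12}]\label{lem-holder}
There exist $\alpha_0\in(0,1)$ and $C>0$, depending only on $n$, $N$ and $p$, such that every weak solution $u\in W^{1,p}(B_1;\mathbb R^N)$ to \eqref{eq-poisson} with bounded $F$ satisfies
\begin{equation*}
    \|Du\|_{C^{0,\alpha_0}(B_{3/4})}\leq C\left(\|u\|_{L^p(B_1)}+\|F\|_{L^\infty(B_1)}^{\frac1{p-1}}\right).
\end{equation*}
\end{lemma}

\begin{lemma}[Linear systems, {\cite[Chapter 5]{GM12}}]\label{lem-linear}
Let $\mathbf A\in C^{0,\alpha_0}(B_2)$ satisfy $\mathbf A\xi\cdot\xi\geq\lambda|\xi|^2$ for all $\xi\in\mathbb R^{N\times n}$ and some $\lambda>0$. Let $w$ be a bounded weak solution to $\operatorname{div}(\mathbf ADw)=\operatorname{div}G$ in $B_2$ with $G$ bounded. Then, for every $\beta\in(0,1)$,
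\begin{equation*}
    [w]_{C^{0,\beta}(B_1)}\leq C\left(\|w\|_{L^\infty(B_2)}+\|G\|_{L^\infty(B_2)}\right).
\end{equation*}
If $G=0$, then $w\in C^1(B_2)$ and $\|Dw\|_{L^\infty(B_1)}\leq C\|w\|_{L^\infty(B_2)}$. The constants depend only on $n$, $N$, $\lambda$, $\alpha_0$, $\beta$ and $\|\mathbf A\|_{C^{0,\alpha_0}(B_2)}$.
\end{lemma}

\begin{theorem}[Time derivative estimates, {\cite[Theorem 1.1]{LLYZ25}}]\label{thm-time}
Let $N=1$, and let $u\in C(Q_1)$ be a bounded viscosity solution to \eqref{eq-parabolic} in $Q_1$. Then $\|u_t\|_{L^\infty(Q_{1/2})}\leq C$, where $C$ depends only on $n$, $p$ and $\|u\|_{L^\infty(Q_1)}$.
\end{theorem}

The next lemma is also standard; see \cite{MW88} for $N=1$. We include the proof because we need it for systems.

\begin{lemma}[Second derivatives]\label{lem-W22}
Let $u:\mathbb R^n\to\mathbb R^N$ be $p$-harmonic. Then $u\in C^1\cap W^{2,2}_{\mathrm{loc}}$ and
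\begin{equation}\label{eq-W22}
    \int_{B_R}|D^2u|^2\,dx\leq C(n)R^{n-2}\sup_{B_{2R}}|Du|^2\quad\text{for all }R>0 .
\end{equation}
Moreover, let $\nu=Du/|Du|$ where $Du\neq0$ and $\nu=0$ elsewhere. Then
\begin{equation}\label{eq-nondiv}
    \Delta u^a=-\varepsilon\,\nu^a_i\nu^b_j\,\partial_{ij}u^b\quad\text{a.e. in }\mathbb R^n .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem-holder} gives $u\in C^1$. For $\delta>0$, let $w$ minimize $\int_{B_{2R}}(\delta^2+|Dw|^2)^{p/2}\,dx$ with the boundary values of $u$. By \cite{Uhl77} and Schauder theory, $w$ is smooth in $B_{2R}$. It solves
\begin{equation*}
    \Delta w^a=-\varepsilon\,\frac{\partial_iw^a\,\partial_jw^b\,\partial_{ij}w^b}{\delta^2+|Dw|^2},
\end{equation*}
so $|\Delta w|\leq\varepsilon|D^2w|$. We multiply the identity
\begin{equation*}
    |D^2w|^2-|\Delta w|^2=\partial_i\left(\partial_{ij}w^a\,\partial_jw^a-\Delta w^a\,\partial_iw^a\right)
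\end{equation*}
by $\eta^2$, where $\eta\in C_c^\infty(B_{2R})$ is nonnegative, $\eta=1$ on $B_R$ and $|D\eta|\leq2/R$. This gives
\begin{equation*}
    (1-\varepsilon^2)\int\eta^2|D^2w|^2\,dx\leq2(1+\varepsilon)\int\eta\,|D^2w|\,|Dw|\,|D\eta|\,dx .
\end{equation*}
By minimality and H\"older's inequality, the mean of $|Dw|^2$ over $B_{2R}$ is at most $\delta^2+\sup_{B_{2R}}|Du|^2$. As $\delta\to0$, lower semicontinuity and the uniqueness of the minimizer of the $p$-energy show that $w\rightharpoonup u$ in $W^{1,p}(B_{2R})$. This proves \eqref{eq-W22}. On the open set $\{Du\neq0\}$, \eqref{eq-nondiv} follows from the chain rule. On $\{Du=0\}$, we have $D^2u=0$ almost everywhere.
\end{proof}

\subsection{Hermite expansions}
We refer to \cite[Chapter 1]{Bog98} for the following facts. Every $v\in L^2(\gamma)$ has an orthogonal expansion $v=\sum_{\ell\geq0}v_\ell$, where $v_\ell$ is a polynomial of degree at most $\ell$ with $\mathcal Nv_\ell=\ell v_\ell$. Differentiation maps the $\ell$-th eigenspace of $\mathcal N$ into the $(\ell-1)$-th one, and
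\begin{equation}\label{eq-hermite}
    \|Dv_\ell\|^2=\ell\|v_\ell\|^2,\qquad\|D^2v_\ell\|^2=\ell(\ell-1)\|v_\ell\|^2,\qquad\|D^3v_3\|^2=6\|v_3\|^2 .
\end{equation}
If $v\in W^{2,2}(\gamma)$, then $\mathcal Nv=\sum\ell v_\ell\in L^2(\gamma)$ and
\begin{equation}\label{eq-parts}
    \langle\varphi,\mathcal Nv\rangle=\langle D\varphi,Dv\rangle\quad\text{for all }\varphi\in W^{1,2}(\gamma).
\end{equation}
Furthermore, $Dv_1=\int Dv\,d\gamma$ and $D^2v_2=\int D^2v\,d\gamma$.

\section{The monotonicity formula}\label{sec-monotone}
We start with an algebraic inequality. Let $\nu\in\mathbb R^{N\times n}$ with $|\nu|\leq1$. For tensors $X=(X^a_{ij})$ and $Y=(Y^a_{ij})$ that are symmetric in $i,j$, define
\begin{equation*}
    g_i(X)\coloneqq\nu^b_jX^b_{ij},\qquad\Lambda^a(X)\coloneqq\nu^a_ig_i(X),\qquad S_{ik}\coloneqq\nu^a_i\nu^a_k,
\end{equation*}
and the symmetric bilinear form
\begin{equation*}
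    \mathcal B(X,Y)\coloneqq g(X)\cdot g(Y)+S_{ik}X^b_{jk}Y^b_{ji}-2\Lambda(X)\cdot\Lambda(Y).
\end{equation*}
The matrix $S$ is nonnegative with trace at most one, and $\Lambda(X)\cdot\Lambda(Y)=S_{ik}\,g_i(X)g_k(Y)$.

\begin{lemma}[Pointwise inequality]\label{lem-pointwise}
For every $X$, we have
\begin{equation*}
    \mathcal B(X,X)\geq0\qquad\text{and}\qquad\mathcal B(X,X)+|\Lambda(X)|^2\leq|X|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
After a rotation of $\mathbb R^n$, the matrix $S$ is diagonal with entries $\sigma_k\in[0,1]$. Let $X_k=(X^b_{jk})_{b,j}\in\mathbb R^{N\times n}$. Then $g_k\coloneqq g_k(X)=\nu\cdot X_k$, so $g_k^2\leq|X_k|^2$. Since $|\Lambda(X)|^2=\sum_k\sigma_kg_k^2$, we obtain
\begin{align*}
    \mathcal B(X,X)&=\sum_k\left[(1-\sigma_k)g_k^2+\sigma_k(|X_k|^2-g_k^2)\right]\geq0,\\
    \mathcal B(X,X)+|\Lambda(X)|^2&=\sum_k\left[(1-\sigma_k)g_k^2+\sigma_k|X_k|^2\right]\leq|X|^2 .\qedhere
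\end{align*}
\end{proof}

In the next two lemmas, $v:\mathbb R^n\to\mathbb R^N$ is any $C^1$ map in $W^{2,2}_{\mathrm{loc}}$ such that $\sup_{B_R}|Dv|$ and $\int_{B_R}|D^2v|^2\,dx$ grow at most polynomially in $R$. In particular, $v\in W^{2,2}(\gamma)$. We do not assume that $v$ solves an equation. The objects $g$, $\Lambda$, $S$ and $\mathcal B$ are formed at each point with $\nu=Dv/|Dv|$, or with $\nu=0$ where $Dv=0$. We write
\begin{equation}\label{eq-Hf}
    H\coloneqq D^2v\qquad\text{and}\qquad f\coloneqq\Lambda(H).
\end{equation}

\begin{lemma}[Integration by parts]\label{lem-parts}
Let $X=(X^a_{ij}(x))$ be symmetric in $i,j$ and have polynomial entries. Then
\begin{equation*}
    \langle\Lambda(X),\mathcal Nv\rangle\leq\int\mathcal B(H,X)\,d\gamma+\|Dv\|\,\|DX\| .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\rho=|Dv|$. Almost everywhere on $\{\rho>0\}$, we have
\begin{equation*}
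    \partial_kv^a=\rho\,\nu^a_k,\qquad\partial_k\rho=g_k(H),\qquad\rho\,\partial_k\nu^a_i=H^a_{ik}-g_k(H)\nu^a_i .
\end{equation*}
Differentiating $\Lambda^a(X)=\nu^a_i\nu^b_jX^b_{ij}$, we find
\begin{align*}
    \partial_kv^a\,\partial_k\big(\Lambda^a(X)\big)
    &=\nu^a_k\big(H^a_{ik}-g_k(H)\nu^a_i\big)g_i(X)+S_{ik}\big(H^b_{jk}-g_k(H)\nu^b_j\big)X^b_{ij}\\
    &\quad+\rho\,S_{ik}\nu^b_j\,\partial_kX^b_{ij}\\
    &=\mathcal B(H,X)+\rho\,S_{ik}\nu^b_j\,\partial_kX^b_{ij}.
\end{align*}
Here we used $\nu^a_kH^a_{ik}=g_i(H)$. Since $|S|\leq1$ and $|\nu|=1$, the last term is at most $\rho|DX|$ in absolute value.

To handle the critical set, choose a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $\delta>0$, the map $\zeta(\rho/\delta)\Lambda(X)$ belongs to $W^{1,2}(\gamma)$. Hence \eqref{eq-parts} gives
\begin{equation*}
    \langle\zeta(\rho/\delta)\Lambda(X),\mathcal Nv\rangle
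    \leq\int\zeta(\rho/\delta)\,\mathcal B(H,X)\,d\gamma+\int\rho\,|DX|\,d\gamma
    +\int\frac\rho\delta\,\zeta'(\rho/\delta)\,\Lambda(H)\cdot\Lambda(X)\,d\gamma .
\end{equation*}
The last integrand is bounded by $C|H||X|\mathbf 1_{\{0<\rho\leq2\delta\}}$, so its integral tends to zero with $\delta$. Both $\Lambda(X)$ and $\mathcal B(H,X)$ vanish on $\{\rho=0\}$. We conclude by dominated convergence and the Cauchy--Schwarz inequality.
\end{proof}

We now come to the main estimate. Put
\begin{equation*}
    A_1\coloneqq\|v_1\|^2,\quad A_2\coloneqq2\|v_2\|^2,\quad A_3\coloneqq6\|v_3\|^2,\quad A_4\coloneqq\sum_{\ell\geq4}\ell(\ell-1)\|v_\ell\|^2,
\end{equation*}
and
\begin{equation*}
    \psi\coloneqq-v_1+2v_2+3\sum_{\ell\geq3}\ell v_\ell .
\end{equation*}

\begin{lemma}[Main estimate]\label{lem-main}
We have
\begin{equation*}
    \langle f,\psi\rangle\leq1.07\,A_1+0.7991\,A_2+7.14\,A_3+8.25\,A_4 .
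\end{equation*}
\end{lemma}

\begin{proof}
Split $H=X+R$, where
\begin{equation*}
    X\coloneqq D^2v_2+\frac13D^2v_3\qquad\text{and}\qquad R\coloneqq\frac23D^2v_3+\sum_{\ell\geq4}D^2v_\ell .
\end{equation*}
By \eqref{eq-hermite}, $\|DX\|=\frac13\sqrt{A_3}$. We have $f=\Lambda(X)+\Lambda(R)$ and $\mathcal B(H,X)=\mathcal B(H,H)-\mathcal B(H,R)$. Applying Lemma~\ref{lem-parts} to $\frac35\langle\Lambda(X),\mathcal Nv\rangle$, we obtain
\begin{equation}\label{eq-split}
\begin{aligned}
    \langle f,\psi\rangle&\leq\left\langle f,\psi-\tfrac35\mathcal Nv\right\rangle+\tfrac35\langle\Lambda(R),\mathcal Nv\rangle\\
    &\quad+\tfrac35\int\mathcal B(H,H)\,d\gamma-\tfrac35\int\mathcal B(H,R)\,d\gamma+\tfrac15\sqrt{A_3}\,\|Dv\| .
\end{aligned}
\end{equation}
Since $\mathcal B$ is nonnegative, Young's inequality gives
\begin{align*}
    \left\langle f,\psi-\tfrac35\mathcal Nv\right\rangle&\leq\tfrac{31}{50}\|\Lambda(H)\|^2+\tfrac{25}{62}\left\|\psi-\tfrac35\mathcal Nv\right\|^2,\\
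    \tfrac35\langle\Lambda(R),\mathcal Nv\rangle&\leq\tfrac92\|\Lambda(R)\|^2+\tfrac1{50}\|\mathcal Nv\|^2,\\
    -\tfrac35\mathcal B(H,R)&\leq\tfrac92\mathcal B(R,R)+\tfrac1{50}\mathcal B(H,H),\\
    \tfrac15\sqrt{A_3}\,\|Dv\|&\leq A_3+\tfrac1{100}\|Dv\|^2 .
\end{align*}
After these are inserted in \eqref{eq-split}, $|\Lambda(H)|^2$ and $\mathcal B(H,H)$ both have coefficient $\frac{31}{50}$. Likewise, $|\Lambda(R)|^2$ and $\mathcal B(R,R)$ both have coefficient $\frac92$. Lemma~\ref{lem-pointwise} therefore yields
\begin{equation}\label{eq-reduced}
    \langle f,\psi\rangle\leq\tfrac{31}{50}\|H\|^2+\tfrac92\|R\|^2+A_3+\tfrac1{50}\|\mathcal Nv\|^2+\tfrac1{100}\|Dv\|^2+\tfrac{25}{62}\left\|\psi-\tfrac35\mathcal Nv\right\|^2 .
\end{equation}

Each term on the right is diagonal in the Hermite expansion. For $\ell\geq4$, we use $\ell^2\leq\frac43\ell(\ell-1)$ and $\ell\leq\frac13\ell(\ell-1)$. Then
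\begin{align*}
    \|H\|^2&=A_2+A_3+A_4,&\|\mathcal Nv\|^2&\leq A_1+2A_2+\tfrac32A_3+\tfrac43A_4,\\
    \|R\|^2&=\tfrac49A_3+A_4,&\|Dv\|^2&\leq A_1+A_2+\tfrac12A_3+\tfrac13A_4 .
\end{align*}
Moreover, $\psi-\frac35\mathcal Nv=-\frac85v_1+\frac45v_2+\frac{12}5\sum_{\ell\geq3}\ell v_\ell$, so
\begin{equation*}
    \tfrac{25}{62}\left\|\psi-\tfrac35\mathcal Nv\right\|^2\leq\tfrac1{31}\left(32A_1+4A_2+108A_3+96A_4\right).
\end{equation*}
The resulting coefficients in \eqref{eq-reduced} are
\begin{align*}
    A_1:&\quad\tfrac1{50}+\tfrac1{100}+\tfrac{32}{31}=0.03+\tfrac{32}{31}<1.07,\\
    A_2:&\quad\tfrac{31}{50}+\tfrac2{50}+\tfrac1{100}+\tfrac4{31}=0.67+\tfrac4{31}<0.7991,\\
    A_3:&\quad\tfrac{31}{50}+2+1+\tfrac3{100}+\tfrac1{200}+\tfrac{108}{31}=3.655+\tfrac{108}{31}<7.14,\\
    A_4:&\quad\tfrac{31}{50}+\tfrac92+\tfrac2{75}+\tfrac1{300}+\tfrac{96}{31}=5.15+\tfrac{96}{31}<8.25 .\qedhere
\end{align*}
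\end{proof}

It remains to bring in the equation.

\begin{proof}[Proof of Theorem~\ref{thm-monotone}]
For $r>0$, let $v=u^r$. This map is $p$-harmonic. By Lemma~\ref{lem-W22}, it satisfies the hypotheses of Lemmas~\ref{lem-parts} and \ref{lem-main}, and $\Delta v=-\varepsilon f$ with $f$ as in \eqref{eq-Hf}.

By \eqref{eq-W22} and the growth of $Du$, the curve $r\mapsto u^r$ is locally Lipschitz with values in $W^{1,2}(\gamma)$. Its derivative is given by
\begin{equation}\label{eq-flow}
    r\,\partial_rv=x\cdot Dv-v=\mathcal Nv-v+\Delta v=\mathcal Nv-v-\varepsilon f .
\end{equation}
Consequently, for every bounded sequence $(c_\ell)$ and almost every $r$,
\begin{equation}\label{eq-derivative}
    \frac r2\frac d{dr}\sum_{\ell\geq1}c_\ell\,\ell\|v_\ell\|^2
    =\sum_{\ell\geq1}c_\ell\,\ell(\ell-1)\|v_\ell\|^2-\varepsilon\Big\langle f,\sum_{\ell\geq1}c_\ell\,\ell v_\ell\Big\rangle .
\end{equation}

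(i) Since $Dv_1=m$ and $Dv_2=Mx$, the definition \eqref{eq-W} reads
\begin{equation*}
    W=-\|v_1\|^2+2\|v_2\|^2+3\sum_{\ell\geq3}\ell\|v_\ell\|^2 .
\end{equation*}
In particular, $W\leq-A_1+A_2+\frac32A_3+A_4$. Taking $c_1=-1$, $c_2=1$ and $c_\ell=3$ for $\ell\geq3$ in \eqref{eq-derivative}, we get
\begin{equation*}
    \frac r2W'=A_2+3A_3+3A_4-\varepsilon\langle f,\psi\rangle .
\end{equation*}
Therefore
\begin{equation*}
    \frac r2W'-\alpha_pW\geq\alpha_pA_1+(1-\alpha_p)A_2+\left(3-\tfrac32\alpha_p\right)A_3+(3-\alpha_p)A_4-\varepsilon\langle f,\psi\rangle .
\end{equation*}
By \eqref{eq-alpha} and $\varepsilon\leq1/4$, we have
\begin{equation*}
    \frac{\alpha_p}\varepsilon>3,\qquad\frac{1-\alpha_p}\varepsilon=0.7995,\qquad
    \frac{3-\frac32\alpha_p}\varepsilon\geq6+\tfrac32\cdot0.7995>7.19,\qquad
    \frac{3-\alpha_p}\varepsilon>8.79 .
\end{equation*}
Each of these numbers exceeds the corresponding coefficient in Lemma~\ref{lem-main}. Hence $rW'\geq2\alpha_pW$ almost everywhere, which proves (i).

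(ii) Suppose that $u$ is not affine. We first show that $W(r)>0$ for large $r$. Let
\begin{equation*}
    V(r)\coloneqq\|Dv-m\|^2=\sum_{\ell\geq2}\ell\|v_\ell\|^2 .
\end{equation*}
Then $0<V\leq\|H\|^2$ and $W\geq V-|m|^2$. We also have $\|f\|\leq\|H\|$ and $\|\sum_{\ell\geq2}\ell v_\ell\|^2\leq2\|H\|^2$. So \eqref{eq-derivative}, with $c_1=0$ and $c_\ell=1$ for $\ell\geq2$, gives
\begin{equation}\label{eq-V}
    rV'\geq2(1-\sqrt2\,\varepsilon)\|H\|^2\geq\|H\|^2\geq V .
\end{equation}
Thus $V(r)\to\infty$ as $r\to\infty$.

Projecting \eqref{eq-flow} onto the first eigenspace gives $r\,\partial_rv_1=-\varepsilon f_1$. Together with \eqref{eq-V}, this implies
\begin{equation*}
    r|m'|=\varepsilon\|f_1\|\leq\frac14\|H\|\leq\frac{\|H\|^2}{4\sqrt V}\leq\frac{rV'}{4\sqrt V}=\frac r2\big(\sqrt V\big)' .
\end{equation*}
Hence $|m(r)|\leq|m(1)|+\frac12\sqrt{V(r)}$ for $r\geq1$, and so $W(r_0)>0$ for some $r_0\geq1$.

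By (i), $W(r)\geq cr^{2\alpha_p}$ for all $r\geq r_0$, with $c>0$. On the other hand,
\begin{equation*}
    W(r)\leq3\int|Du(rx)|^2\,d\gamma(x)\leq Cr^{2\beta}\quad\text{for }r\geq1 .
\end{equation*}
Since $\beta<\alpha_p$, this is a contradiction.
\end{proof}

\begin{remark}
The weights in \eqref{eq-W} and the threshold $9/4$ have not been optimized. However, the bound $\sqrt3-1$ in \eqref{eq-model} is smaller than $1/(p-1)$ only if $p<(3+\sqrt3)/2\approx2.37$. A substantially larger range would thus need more information than Lemmas~\ref{lem-pointwise} and \ref{lem-parts} provide.
\end{remark}

\section{Applications}\label{sec-applications}

\subsection{Elliptic equations and systems}
The following lemma turns the Liouville theorem into a local estimate.

\begin{lemma}[Pointwise estimates]\label{lem-transfer}
Let $\beta\in(0,\alpha_p)$, and let $u$ be a weak solution to \eqref{eq-poisson} in $B_1$ with $\|Du\|_{L^\infty(B_1)}\leq1$ and $\|F\|_{L^\infty(B_1)}\leq1$. Assume that either $F=0$ or $\beta\leq1/(p-1)$. Then
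\begin{equation}\label{eq-pointwise}
    |Du(x)-Du(0)|\leq C|x|^\beta\quad\text{for all }x\in B_1 .
\end{equation}
If $F=0$ and $Du(0)\neq0$, then $u$ is $C^2$ near the origin and
\begin{equation}\label{eq-hessian}
    |D^2u(0)|\leq C|Du(0)|^{1-1/\beta}.
\end{equation}
Here $C>0$ depends only on $n$, $N$, $p$ and $\beta$.
\end{lemma}

\begin{proof}
\emph{Step 1: growth of the gradient.} We claim that
\begin{equation}\label{eq-growth}
    \sup_{B_r}|Du|\leq C\big(|Du(0)|+r^\beta\big)\quad\text{for all }r\in(0,1].
\end{equation}
If not, there are solutions $u_j$ with right-hand sides $F_j$ as in the statement, and radii $s_j\in(0,1]$, such that
\begin{equation*}
    \Theta_j\coloneqq\sup_{s_j\leq r\leq1}\frac{\sup_{B_r}|Du_j|}{|Du_j(0)|+r^\beta}\longrightarrow\infty .
\end{equation*}
Each $\Theta_j$ is finite. Choose $r_j\in[s_j,1]$ such that
\begin{equation*}
    \mu_j\coloneqq\sup_{B_{r_j}}|Du_j|\geq\frac{\Theta_j}2\big(|Du_j(0)|+r_j^\beta\big).
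\end{equation*}
Since $\mu_j\leq1$, we have $r_j\to0$. The maps $w_j(x)=(u_j(r_jx)-u_j(0))/(r_j\mu_j)$ satisfy
\begin{equation*}
    \sup_{B_1}|Dw_j|=1,\qquad|Dw_j(0)|\leq\frac2{\Theta_j},\qquad\sup_{B_R}|Dw_j|\leq2R^\beta\quad\text{for }1\leq R\leq\frac1{r_j}.
\end{equation*}
They solve $-\Delta_pw_j=r_j\mu_j^{1-p}F_j(r_j\,\cdot)$. This right-hand side either vanishes or, when $\beta\leq1/(p-1)$, is bounded by
\begin{equation*}
    r_j\mu_j^{1-p}\leq\big(r_j^\beta/\mu_j\big)^{p-1}\leq(2/\Theta_j)^{p-1}.
\end{equation*}
By Lemma~\ref{lem-holder}, a subsequence converges in $C^1_{\mathrm{loc}}(\mathbb R^n)$ to a $p$-harmonic map $w$ with $Dw(0)=0$, $\sup_{B_1}|Dw|=1$ and $|Dw(x)|\leq2(1+|x|)^\beta$. Such a map is not affine, which contradicts Theorem~\ref{thm-monotone}\,(ii). This proves \eqref{eq-growth}.

\emph{Step 2: the nondegenerate scale.} Let $\mu=|Du(0)|$. If $\mu=0$, then \eqref{eq-growth} gives \eqref{eq-pointwise}. Otherwise, set
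\begin{equation*}
    r_0\coloneqq\mu^{1/\beta}\leq1\qquad\text{and}\qquad w(x)\coloneqq\frac{u(r_0x)-u(0)}{\mu r_0}.
\end{equation*}
Then $|Dw(0)|=1$, and $|Dw|\leq C$ in $B_1$ by \eqref{eq-growth}. Moreover, $-\Delta_pw=\widetilde F$, where $\widetilde F=\mu^{1/\beta-(p-1)}F(r_0\,\cdot)$ satisfies $|\widetilde F|\leq1$ in both cases of the hypothesis. By Lemma~\ref{lem-holder}, $\|Dw\|_{C^{0,\alpha_0}(B_{3/4})}\leq C$. Hence $|Dw-Dw(0)|\leq1/2$ in $B_{3\kappa}$ for some $\kappa\in(0,1/4)$ depending only on $n$, $N$, $p$ and $\beta$.

Let $\mathcal A(\xi)=|\xi|^{p-2}\xi$, let $e$ be a unit vector, and let $0<h<\kappa$. The difference quotient $z=(w(\cdot+he)-w)/h$ satisfies $|z|\leq C$ and $\operatorname{div}(\mathbf ADz)=\operatorname{div}G$ in $B_{2\kappa}$, where
\begin{equation*}
    \mathbf A(x)=\int_0^1D\mathcal A\big((1-s)Dw(x)+sDw(x+he)\big)\,ds,\qquad
    G(x)=-\int_0^1\widetilde F(x+she)\otimes e\,ds .
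\end{equation*}
The arguments of $D\mathcal A$ have norm between $1/2$ and $3/2$. So $\mathbf A$ is elliptic and bounded in $C^{0,\alpha_0}$, uniformly in $h$. Applying Lemma~\ref{lem-linear} and letting $h\to0$, we get $[Dw]_{C^{0,\beta}(B_\kappa)}\leq C$. Scaling back,
\begin{equation*}
    |Du(x)-Du(0)|\leq C\mu\,(|x|/r_0)^\beta=C|x|^\beta\quad\text{for }|x|<\kappa r_0 .
\end{equation*}
For $|x|\geq\kappa r_0$, we have $\mu\leq C|x|^\beta$, and \eqref{eq-pointwise} follows from \eqref{eq-growth}.

Finally, if $F=0$, the second part of Lemma~\ref{lem-linear} shows that the derivatives of $w$ are Lipschitz in $B_\kappa$, with a uniform bound. They solve the same system with $h=0$, so they are $C^1$ by the same lemma. Thus $|D^2u(0)|\leq C\mu/r_0$, which is \eqref{eq-hessian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $L=C_0\big(\|u\|_{L^p(B_1)}+\|F\|_{L^\infty(B_1)}^{1/(p-1)}\big)$, which we may assume to be positive. By Lemma~\ref{lem-holder}, we can choose $C_0=C_0(n,N,p)\geq1$ so that $|Du|\leq L$ in $B_{3/4}$. For $x_0\in B_{1/2}$, the map $x\mapsto4L^{-1}u(x_0+x/4)$ satisfies the hypotheses of Lemma~\ref{lem-transfer} with $\beta=1/(p-1)$. This value of $\beta$ is admissible by \eqref{eq-gap}. Therefore
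\begin{equation*}
    |Du(x)-Du(x_0)|\leq CL|x-x_0|^{\frac1{p-1}}\quad\text{for }|x-x_0|<\frac14 .
\end{equation*}
For more distant pairs of points in $B_{1/2}$, the bound $|Du|\leq L$ suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-homogeneous}]
The H\"older estimate follows from the preceding proof with $F=0$ and any $\beta<\alpha_p$.

For the last assertion, use \eqref{eq-gap} to fix $\beta\in(1/(p-1),\alpha_p)$. By \eqref{eq-hessian} and rescaling, the flux $J=|Du|^{p-2}Du$ is $C^1$ on $\{Du\neq0\}$. There it satisfies
\begin{equation*}
    |DJ|\leq C|Du|^{p-1-1/\beta},
\end{equation*}
with $C$ uniform on compact subsets of $B_1$. The exponent is positive, so $DJ$ tends to zero at the critical set. If $Du(x_0)=0$, then $|J(x)|\leq C|x-x_0|^{(p-1)\beta}$ near $x_0$, and $(p-1)\beta>1$. Hence $J$ is differentiable at $x_0$ with $DJ(x_0)=0$. It follows that $J\in C^1(B_1)$.
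\end{proof}

\subsection{Parabolic equations}
We finish with the reduction to the elliptic problem introduced in \cite{LLYZ25}.

\begin{proof}[Proof of Theorem~\ref{thm-parabolic}]
Let $\beta=1/(p-1)$. By Theorem~\ref{thm-time} and a covering argument, $|u_t|\leq C$ in $Q_{3/4}$. Hence, for almost every $t\in(-9/16,0]$, the function $u(\cdot,t)$ is a weak solution to
\begin{equation*}
    -\Delta_pu(\cdot,t)=-u_t(\cdot,t)\quad\text{in }B_{3/4},
\end{equation*}
with a uniformly bounded right-hand side. Theorem~\ref{thm-main} and another covering give $\|u(\cdot,t)\|_{C^{1,\beta}(B_{5/8})}\leq C$. Since $u$ is continuous, this bound extends to every $t\in(-9/16,0]$. This is the spatial estimate.

Now let $(x,t),(x,s)\in Q_{1/2}$ with $t\neq s$, and put $w=u(\cdot,t)-u(\cdot,s)$. In $B_{5/8}$, we have $|w|\leq C|t-s|$ and $[Dw]_{C^{0,\beta}}\leq C$. Taylor's formula gives
\begin{equation*}
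    |Dw(x)|\leq C\left(\frac{|t-s|}h+h^\beta\right)\quad\text{for }0<h\leq\frac18 .
\end{equation*}
The choice $h=\frac18|t-s|^{1/p'}$ yields $|Du(x,t)-Du(x,s)|\leq C|t-s|^{1/p}$.
\end{proof}

\end{document}
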